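\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}

\title{H\"older stable boundary rigidity from short fan-beam scans}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the recovery of a simple Riemannian surface from travel times whose sources lie in an arbitrarily short boundary arc, or in any set of positive length. For a short arc, the linearization is a limited-angle tensor tomography problem, which has invisible singularities and admits no H\"older estimate. We prove that the nonlinear problem is nevertheless H\"older stable at every real-analytic simple metric. The competing metrics are smooth, simple and known near the boundary. They need not be analytic, nor close or conformal to the reference metric. The proof rests on a quadratic correction to the lowest moment condition, which turns out to be the derivative of a function with positive imaginary part. We also show that the estimate fails at some smooth reference metrics.
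\end{abstract}

\section{Introduction}

This article exhibits a setting in which the boundary rigidity problem is far more stable than its linearization. Singularities that a short fan-beam scan cannot see at first order are seen at second order, and they cannot cancel one another there.

The boundary rigidity problem asks whether the distances between boundary points determine a compact Riemannian manifold, up to diffeomorphisms fixing the boundary. Its linearization is the geodesic X-ray transform $I$ on symmetric $2$-tensors. In fan-beam acquisition, sources move along the boundary, and each one sends a fan of geodesics through the medium. When only part of the boundary can carry sources, one wants to know (i) whether the data still determine the metric, and (ii) with what modulus of continuity.

On question (i), with complete data, simple surfaces are boundary rigid by Pestov and Uhlmann \cite{PU05}, and tensor tomography on them was settled in \cite{PSU13}. The recent preprints \cite{TwoLocal,LensSurf} go much further. They prove local uniqueness theorems, solenoidal injectivity on simple manifolds of any dimension, and lens rigidity of non-trapping surfaces with strictly convex boundary.

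On question (ii), Lipschitz or H\"older estimates are available for complete data \cite{Muk,SU05}, and for partial data in dimension at least three \cite{SUV}. In these results every covector over the region to be recovered is conormal to a measured geodesic. The linearization is then stable, and its stability can be passed to the nonlinear problem, see \cite{SU09} for a general principle. A short scan of a surface violates this visibility condition. An open set of covectors is invisible \cite{Quinto}, and the linear problem is severely ill-posed \cite{Davison,KRS}. It is natural to expect the same of the nonlinear problem, unless the unknown is confined to a finite-dimensional family as in \cite{Carstea}.

The main result below shows that this expectation is wrong at every real-analytic simple metric. To the author's knowledge, it is the first H\"older estimate for boundary rigidity of surfaces in the presence of invisible singularities. The mechanism is the following. An invisible oscillation of amplitude $\delta$ bends the rays and leaves a mean shift of order $\delta^2$ in the travel times. As a function of the complexified source position, this shift has double poles at the sources from which the oscillation would have been visible. All these poles come with the same sign. The linear terms have no poles at all, so they cannot compensate.

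The starting point is the description by Monard \cite{Monard} of fan-beam data on the Euclidean disk, where the Helgason--Ludwig moment conditions are identified with the range characterization of \cite{PU04}. Here we derive a curved, nonlinear version of the lowest moment condition. Several tools are borrowed. Complexifying the parameter of a family of rays is the method of Novikov \cite{Novikov}, see also \cite{Bal,Monard26}. Comparing two metrics through fiberwise holomorphic first integrals goes back to \cite{PU05,SaU}. The use of defect measures to capture second-order effects of oscillations is due to Tartar \cite{Tartar} and G\'erard \cite{Gerard}. A sign in the second variation was exploited, with complete data, in \cite{CDS}. In a similar spirit, the Euclidean metric is distinguished from all others by finitely many wave measurements in \cite{ORS}.

\section{Statement of the main results}

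A compact surface is \emph{simple} if it is non-trapping, has strictly convex boundary and has no conjugate points. It is then a disk, and any two points are joined by a unique geodesic, which is minimizing. Throughout, $(M,g_0)$ is a simple surface whose metric and boundary are real-analytic. We parameterize $\partial M$ analytically and counterclockwise by $\beta\in\mathbb R/2\pi\mathbb Z$. For $x$ in the interior, $v_\beta(x)$ denotes the unit velocity at $x$ of the $g_0$-geodesic issued from the source $\beta$.

\medskip\noindent{\bf Data and unknowns.} Fix a compact set $K$ in the interior of $M$ and a closed set of sources $E\subset\partial M$ of positive length. Let $\cS$ be the set of smooth simple metrics on $M$ that equal $g_0$ outside $K$, with the $C^\infty$ topology. Define
\[
\eps(g,g')=\sup_{E\times\partial M}|d_g-d_{g'}|,\qquad
\Delta_k(g,g')=\inf_\psi\|\psi^*g-g'\|_{C^k(M)},
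\]
where $\psi$ runs over the diffeomorphisms of $M$ fixing $\partial M$ pointwise.

\medskip\noindent{\bf Main results.}

\begin{theorem}[Stability]\label{thm:main}
There is an exponent $\gamma>0$, depending only on $(M,g_0)$, $K$ and $E$, with the following property. For every $k\ge0$ and every compact set $\mathcal G\subset\cS$, there is a constant $C$ such that
\begin{equation}\label{eq:main}
\Delta_k(g,g_0)\le C\,\eps(g,g_0)^\gamma\qquad\text{for all }g\in\mathcal G.
\end{equation}
\end{theorem}

We call the scan \emph{short} if there are a closed arc $\Gamma\supset E$, an interior point $x_0$ of $K$ and a covector $\xi_0$ at $x_0$ such that $\xi_0(v_\beta(x_0))>0$ for all $\beta\in\Gamma$. If $K$ has nonempty interior, every sufficiently small arc gives a short scan.

\begin{theorem}[Failure at smooth metrics]\label{thm:fail}
Suppose that the scan is short. Then every neighborhood of $g_0$ in $\cS$ contains a metric $g_*$ and a sequence $g_i\to g_*$ such that $\Delta_0(g_i,g_*)>0$ and
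\[
\eps(g_i,g_*)=O\big(\Delta_0(g_i,g_*)^s\big)\qquad\text{for every }s>0.
\]
\end{theorem}

\begin{remark}\rm
\begin{itemize}
\item[$(i)$] Near $g_0$, finitely many derivatives suffice. For each $k$ there are $k'$ and $C$ such that \eqref{eq:main} holds for all $g\in\cS$ with $\|g-g_0\|_{C^{k'}}\le1/C$. Otherwise, counterexamples with $k'=C=j$ would form, together with $g_0$, a compact set violating Theorem \ref{thm:main}.
\item[$(ii)$] Taking $k=0$ shows that a short scan controls the complete data: $\sup_{\partial M\times\partial M}|d_g-d_{g_0}|\le C\eps(g,g_0)^\gamma$ on $\mathcal G$.
\item[$(iii)$] For a short scan, the linearization of \eqref{eq:main} at $g_0$ is false for every $\gamma$. Take a function $t$ with $dt(x_0)=\xi_0$ and a cutoff $\chi$ near $x_0$. By non-stationary phase, $I(\chi\cos(Lt)g_0)=O(L^{-\infty})$ on the geodesics from $E$, whereas the solenoidal parts of these tensors stay bounded below in $L^2$.
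\item[$(iv)$] The exponent is explicit in terms of a harmonic measure, see \eqref{eq:gamma}. The constant $C$ comes from compactness and is not effective.
\end{itemize}
\end{remark}

\noindent{\bf Outline.} Section \ref{sec:complex} introduces complex sources and a holomorphic family of left inverses for the transport operators. Section \ref{sec:unique} proves the uniqueness statement needed to localize the problem near $g_0$. Theorem \ref{thm:main} is proved in Section \ref{sec:stab} and Theorem \ref{thm:fail} in Section \ref{sec:fail}. Section \ref{sec:ext} describes the limits of the method.

\section{Fans with a complex source}\label{sec:complex}

Choose an isothermal coordinate $z$ mapping $M$ onto the closed unit disk, so that $g_0=e^{2\lambda}|dz|^2$. Fix radii $r_0<r_1<\dots<r_4<1$ such that $K\subset\{|z|\le r_0\}$ and all circles $|z|=r$ with $r_0\le r\le1$ are strictly convex. Put
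\[
B_i=\{|z|\le r_i\},\qquad N=B_4.
\]
If a simple metric equals $g_0$ outside $B_i$, then $|z|$ has no local maximum outside $B_i$ along its geodesics. Hence a geodesic that leaves $B_i$ never returns to it.

The function $\tau(x,\beta)=d_{g_0}(x,\beta)$ is real-analytic near $N\times\partial M$. It therefore extends holomorphically in $\beta$ to a strip $|\Ima\beta|<2a$, and we write
\[
\Sigma=\{\beta\in\mathbb C/2\pi\mathbb Z:\ 0<\Ima\beta<a\}.
\]
Below, $d$ and $\nabla$ act in $x$, and $\langle\cdot,\cdot\rangle$ is the complex \emph{bilinear} extension of $g_0$. The field $v_\beta=\nabla\tau$ satisfies $\langle v_\beta,v_\beta\rangle=1$, so
\[
v_\beta=e^{-\lambda}(\cos\theta\,\partial_1+\sin\theta\,\partial_2),\qquad \theta(x,\beta+2\pi)=\theta(x,\beta)+2\pi,
\]
with $\theta$ holomorphic in $\beta$. By simplicity, $\kappa:=\partial_\beta\theta$ is positive for real $\beta$. After decreasing $a$, the function $\kappa$ has no zeros and $\Ima\theta$ is comparable to $\Ima\beta$ on $N\times\overline\Sigma$.

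Let $b=\partial_\beta\tau$. Then $\nabla b=\kappa v_\beta^\perp$, where $\perp$ is rotation by $\pi/2$. Consequently
\begin{equation}\label{eq:omega}
v_\beta b=0,\qquad \omega_\beta:=d\tau\wedge db=\kappa\,d\mathrm{vol},\qquad (v_\beta\varphi)\,\omega_\beta=d\varphi\wedge db .
\end{equation}
For real $\beta$, the pair $(\tau,b)$ gives fan-beam coordinates: $-b$ is the scalar product of the initial velocity with $\partial_\beta$, so $b$ labels the geodesics of the fan. By Stokes' formula,
\begin{equation}\label{eq:moments}
\int_N(v_\beta\varphi)\,b^l\,\omega_\beta=0,\qquad \varphi\in C_c^\infty(N^{\rm int}),\quad l\ge0 .
\end{equation}

\begin{lemma}\label{lem:coord}
The map $x\mapsto(\sigma,\rho)=(\Rea b,\ \Ima b/\Ima\beta)$ extends smoothly to real $\beta$. If $a$ is small, it is an orientation-preserving embedding of $N$ for every $\beta\in\overline\Sigma$.
\end{lemma}

\begin{proof}
For real $\beta$ the extension is $(b,\partial_\beta b)$. Differentiating $v_\beta b=0$ in $\beta$ gives $v_\beta(\partial_\beta b)=-\kappa^2$. So the Jacobian in the frame $(v_\beta,v_\beta^\perp)$ is $\kappa^3>0$. The map is injective because $b$ determines the geodesic, the geodesic meets $N$ in an interval, and $\partial_\beta b$ is strictly monotone there. Being an embedding is an open condition.
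\end{proof}

We fix such an $a$ from now on.

\begin{proposition}\label{prop:R}
There are linear operators $R_\beta:C_c^\infty(N^{\rm int})\to C^\infty(N)$, for $\beta\in\overline\Sigma$, such that:
\begin{itemize}
\item[$(i)$] $R_\beta v_\beta\varphi=\varphi$ for all $\varphi\in C_c^\infty(N^{\rm int})$.
\item[$(ii)$] $\|R_\beta F\|_{C^k}\le C_k\|F\|_{C^{k+1}}$ uniformly in $\beta$. The map $\beta\mapsto R_\beta F\in C^\infty(N)$ is continuous on $\overline\Sigma$ and holomorphic on $\Sigma$.
\item[$(iii)$] For $\beta\in\Sigma$, $R_\beta$ is a classical pseudodifferential operator on $N^{\rm int}$ of order $-1$, with principal symbol $1/(i\xi(v_\beta))$. It is bounded from $L^2$ to $H^1$, locally uniformly in $\beta\in\Sigma$.
\end{itemize}
\end{proposition}

\begin{proof}
For $\beta\in\Sigma$, Lemma \ref{lem:coord} shows that $b(\cdot,\beta)$ embeds $N$ in $\mathbb C$ and preserves orientation. Set
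\[
R_\beta F(x)=\frac1{2\pi i}\int_N\frac{F(y)\,\omega_\beta(y)}{b(x,\beta)-b(y,\beta)} .
\]
By \eqref{eq:omega}, $(i)$ is the Cauchy--Pompeiu formula in the coordinate $b$. In that coordinate, $R_\beta$ is a smooth multiplication followed by the Cauchy transform. This gives $(iii)$, the symbol being determined by $(i)$. The integrand is holomorphic in $\beta$ and is $O(|x-y|^{-1})$ locally uniformly, so $R_\beta F(x)$ is holomorphic for each $x$.

To reach the real axis, put $t=\Ima\beta$ and write $\omega_\beta=J_\beta\,d\sigma\wedge d\rho$. The coordinates $(\sigma,\rho)$ and the function $J_\beta$ depend smoothly on $\beta\in\overline\Sigma$. In these coordinates,
\[
2\pi i\,R_\beta F=\frac1{\sigma+it\rho}*(J_\beta F)=\operatorname{Log}(\sigma+it\rho)*\partial_\sigma(J_\beta F),
\]
with the principal branch of the logarithm. On bounded sets the last kernel is dominated by $|\log|\sigma||+C$, and it converges almost everywhere as $t\downarrow0$. It thus extends continuously to $t=0$ in $L^1_{\rm loc}$. This defines $R_\beta$ on $\overline\Sigma$ and proves the bound and the continuity in $(ii)$. Holomorphy with values in $C^\infty(N)$ follows from Morera's theorem, and $(i)$ extends by continuity.
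\end{proof}

\section{Uniqueness}\label{sec:unique}

The next statement serves only to reduce Theorem \ref{thm:main} to metrics close to $g_0$. We make no claim of novelty for it; compare the continuation arguments in \cite{LensSurf}.

\begin{proposition}\label{prop:unique}
If $g\in\cS$ and $\eps(g,g_0)=0$, then $g=\psi^*g_0$ for a diffeomorphism $\psi$ equal to the identity outside $B_0$.
\end{proposition}

The surface $(N,g)$ is simple. Let $SN$ be its unit circle bundle and $X$ its geodesic vector field. A function on $SN$ is called \emph{holomorphic} if it has no negative Fourier modes along the fibers. We use the following result \cite[Theorem 4.1]{PSU12}, see also \cite{SaU}: on a simple surface, if $F\in C^\infty(SN)$ has only the modes $-1,0,1$, then $Xr=F$ has a smooth holomorphic solution.

\begin{lemma}\label{lem:W}
For each $\beta\in\partial M$ there is a holomorphic $W\in C^\infty(SN)$ with $XW=0$ whose zeros are exactly the velocities of the $g$-geodesics issued from $\beta$.
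\end{lemma}

\begin{proof}
Use an oriented $g$-orthonormal frame to identify each fiber with $\{|\zeta|=1\}$, and let $\zeta_\beta(x)$ be the velocity of the fan at $x$. The map sending a vector to the source of its geodesic is a submersion $SN\to\partial M$. Pull back the Dirac mass at $\beta$ by this map. The result $D$ satisfies $XD=0$, and in each fiber it is a positive multiple of the Dirac mass at $\zeta_\beta(x)$. In terms of its Fourier modes, put
\[
H=D_0+2\sum_{l>0}D_l=c(x)\,\frac{\zeta_\beta+\zeta}{\zeta_\beta-\zeta},\qquad c>0\text{ smooth},
\]
the last expression being a boundary value from $|\zeta|<1$. Since $X$ shifts modes by $\pm1$, $XH$ is smooth and has only the modes $-1,0,1$. Choose a smooth holomorphic $r$ with $Xr=-XH$, and add a constant so that $\Rea r\ge1$. Set
\[
W=\frac1{H+r}=\frac{\zeta_\beta-\zeta}{c(\zeta_\beta+\zeta)+r(\zeta_\beta-\zeta)} .
\]
The last denominator extends holomorphically to $|\zeta|<1$. It has no zero on the closed disk, because $\Rea(H+r)\ge1$ away from $\zeta_\beta$, and it equals $2c\zeta_\beta$ at $\zeta_\beta$. So $W$ is smooth and holomorphic, with the stated zeros. Finally, $XW=0$ off the fan, hence everywhere.
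\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:unique}]
Let $W$ be any smooth holomorphic function on $SN$ with $XW=0$. Since $g=g_0$ near $\partial N$, we may use the isothermal frame there and define
\[
M_l(\beta)=\int_{\partial N}W\big(x,e^{i\theta(x,\beta)}\big)\,b^l\,db,\qquad l\ge0 .
\]
As $\Ima\theta>0$ on $\Sigma$, these functions are holomorphic on $\Sigma$ and continuous on $\overline\Sigma$. For real $\beta$,
\[
M_l(\beta)=\int(W_{\rm out}-W_{\rm in})\,b^l\,db,
\]
where $W_{\rm in}$ and $W_{\rm out}$ are the values of $W$ where the $g_0$-geodesic with source $\beta$ and label $b$ enters and leaves $N$.

Suppose that $\beta$ is a non-isolated point of $E$. Then both first derivatives of $d_g-d_{g_0}$ vanish at $(\beta,\beta')$ for all $\beta'\ne\beta$. The two geodesics from $\beta$ to $\beta'$ thus have the same initial and final velocities, and they coincide outside $N$. Hence $M_l(\beta)=0$. Such points form a set of positive length, so $M_l\equiv0$ by boundary uniqueness for bounded holomorphic functions. By density of polynomials, $W_{\rm out}=W_{\rm in}$ along every $g_0$-geodesic crossing $N$.

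Now fix any $\beta\in\partial M$ and take $W$ from Lemma \ref{lem:W}. A $g_0$-geodesic from $\beta$ is a $g$-geodesic until it enters $N$. So $W_{\rm in}=0$, and therefore $W_{\rm out}=0$. This means that it leaves $N$ along a $g$-geodesic from $\beta$. It follows that $d_g(\beta,\cdot)$ and $d_{g_0}(\beta,\cdot)$ have the same derivative along $\partial M\setminus\{\beta\}$, so they are equal. By \cite{PU05}, two simple metrics on a surface with the same boundary distances differ by a diffeomorphism $\psi$ fixing the boundary. On the connected set $M\setminus B_0$, $\psi$ is a local isometry of $g_0$ that fixes $\partial M$, so it is the identity there.
\end{proof}

\section{A nonlinear moment condition - Proof of Theorem \ref{thm:main}}\label{sec:stab}

Let $\Sigma'=\{a/3\le\Ima\beta\le2a/3\}$, and let $\gamma_0\in(0,1)$ be the minimum over $\Sigma'$ of the harmonic measure of $E$ in $\Sigma$. Fix an integer $m$ and the exponent $\gamma$ by
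\begin{equation}\label{eq:gamma}
m\gamma_0>3,\qquad \gamma=\frac1{2m}.
\end{equation}
Suppose that the theorem fails. Then there are $g_j\in\mathcal G$ with
\begin{equation}\label{eq:contra}
\Delta_k(g_j,g_0)>j\,\eps(g_j,g_0)^\gamma .
\end{equation}
We pass to subsequences freely, and usually omit the index $j$. The left side of \eqref{eq:contra} is bounded, so $\eps(g_j,g_0)\to0$. By compactness and Proposition \ref{prop:unique}, $g_j\to\psi^*g_0$ with $\psi$ the identity outside $B_0$. Both sides of \eqref{eq:contra} are unchanged when $g_j$ is replaced by $\psi_*g_j$. We may therefore assume that $g_j\to g_0$ in $C^\infty$ and that $g_j=g_0$ outside $B_0$.

\subsection{Choice of a representative}

The Beltrami coefficient of $g_j$ is supported in $B_0$ and tends to $0$ in $C^\infty$. Let $z+\phi_j$ be the principal solution of the corresponding Beltrami equation \cite{AB}. Thus $\phi_j$ is holomorphic outside $B_0$, vanishes at infinity, and tends to $0$ in $C^\infty(M)$. Take $\chi_0\in C_c^\infty(B_3^{\rm int})$ equal to $1$ near $B_2$. For large $j$, the map $\Phi=z+\chi_0\phi$ is a diffeomorphism of $M$, and we set $g=\Phi_*g_j$.

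Then $g\to g_0$ in $C^\infty$, $g=g_0$ outside $B_3$, and $g=\Phi_*g_0$ outside $B_2$. On a fixed neighborhood of $B_2$, $g$ is conformal to $g_0$. Write the dual metric as
\[
g^{-1}=\frac{g_0^{-1}+q}{1+f},\qquad q\text{ trace-free}.
\]
Both $f$ and $q$ are real and supported in $B_3$, and $q=0$ near $B_2$. With $A=\{r_1<|z|<r_2\}$, measure the size of the perturbation by
\[
\delta=\|f\|_{L^2(M)}+\|\phi\|_{H^1(A)}\longrightarrow0 .
\]
If $\delta=0$ then $g=g_0$, which \eqref{eq:contra} excludes. The functions $\phi/\delta$ are holomorphic on $|z|>r_1$, vanish at infinity, and are bounded in $H^1(A)$. So they converge to some $\phi_\infty$ in $L^2(A)$, and in $C^\infty$ on $|z|\ge r_2$. It follows that $q/\delta\to q_\infty$ in $C^\infty$. We also have $f/\delta\rightharpoonup f_\infty$ in $L^2$. Hence
\begin{equation}\label{eq:hinf}
\frac{g-g_0}\delta\rightharpoonup h_\infty=f_\infty g_0-q_\infty^\flat,\qquad h_\infty=-\mathcal L_{\chi_0\phi_\infty}g_0\ \text{ outside }B_2,
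\end{equation}
where vector fields are identified with complex functions.

We write $F=O(\delta^{s-})$ if $\|F\|_{C^l}\le C_{l,\eta}\,\delta^{s-\eta}$ for all $l$ and all $\eta>0$, uniformly in the source under consideration. By interpolation, a sequence that is bounded in every $C^l$ and is $O(\delta^s)$ in $L^2$ is $O(\delta^{s-})$. In particular $f$, $q$ and $g-g_0$ are $O(\delta^{1-})$. So the left side of \eqref{eq:contra} is at most $\delta^{1/2}$ for large $j$, and therefore
\begin{equation}\label{eq:epssmall}
\eps:=\eps(g,g_0)\le\delta^m .
\end{equation}

\subsection{The measured fans}

For real $\beta$, let $u=d_g(\cdot,\beta)-\tau(\cdot,\beta)$ on $N$. The eikonal equation for $g$ reads
\[
2v_\beta u+\cN_\beta(u)=0,\qquad \cN_\beta(w):=\langle dw,dw\rangle+q(d\tau+dw,d\tau+dw)-f .
\]
The expression $\cN_\beta$ makes sense for complex $\beta$ and is holomorphic in it. Only $g_0$ is complexified, while $f$ and $q$ are evaluated at real points. Fix $\chi\in C_c^\infty(N^{\rm int})$ equal to $1$ near $B_3$, and put $U=\chi u$.

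\begin{lemma}\label{lem:U}
Uniformly for $\beta\in E$,
\[
U=O(\delta^{1-}),\qquad (1-\chi)U=O(\delta^{m-}),\qquad 2v_\beta U+\cN_\beta(U)=O(\delta^{m-}).
\]
\end{lemma}

\begin{proof}
Since $g\to g_0$ in $C^\infty$ and $g_0$ is simple, $u$ is bounded in every $C^l(N)$. Also $|u|\le C\|g-g_0\|_{C^0}$. Hence $u=O(\delta^{1-})$.

We claim that $|u(x)|\le\eps$ for $x\in N\setminus B_3$. If one of the two geodesics from $\beta$ to $x$ misses $B_3$, it is a geodesic of both metrics, and $u(x)=0$. Otherwise, continue the $g_0$-geodesic beyond $x$ to a point $\beta'\in\partial M$. The continuation stays outside $B_3$, so $d_g(x,\beta')=d_{g_0}(x,\beta')$. Then
\[
d_g(\beta,x)\ge d_g(\beta,\beta')-d_g(x,\beta')\ge d_{g_0}(\beta,x)-\eps .
\]
Exchanging the metrics proves the claim. By \eqref{eq:epssmall}, $u=O(\delta^{m-})$ on $N\setminus B_3$, where $f$ and $q$ vanish. Near $B_3$ we have $U=u$. The lemma follows.
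\end{proof}

The linear theory now shows that the perturbation is purely oscillatory.

\begin{lemma}\label{lem:weak}
We have $q/\delta\to0$ in $C^\infty$ and $f/\delta\rightharpoonup0$ in $L^2$, while $\|f\|_{L^2}\ge c\delta$ for some $c>0$.
\end{lemma}

\begin{proof}
For $\beta\in E$, \eqref{eq:moments} and Lemma \ref{lem:U} give $\int\cN_\beta(U)b^l\omega_\beta=O(\delta^{m-})$. Moreover, $\cN_\beta(U)=q(d\tau,d\tau)-f+O(\delta^{2-})$. Dividing by $\delta$ and passing to the limit,
\[
\int_N h_\infty(v_\beta,v_\beta)\,b^l\,d\tau\wedge db=0,\qquad l\ge0 .
\]
The left side is real-analytic in $\beta$, so it vanishes for all real $\beta$. These integrals are the moments of $Ih_\infty$ along the fans, hence $Ih_\infty=0$. For an analytic simple metric, an $L^2$ symmetric $2$-tensor with vanishing X-ray transform is potential \cite{SU05}. Thus $h_\infty=\mathcal L_Yg_0$ with $Y\in H_0^1(M)$.

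Outside $B_3$, $Y$ is a Killing field vanishing on $\partial M$, so it is zero there. Extend it by zero to $\mathbb C$. A vector field is conformal Killing exactly when it is holomorphic. By \eqref{eq:hinf}, $\dbar Y=0$ near $B_2$, and $\dbar(Y+\chi_0\phi_\infty)=0$ outside $B_2$. So $Y-(1-\chi_0)\phi_\infty$ is entire and vanishes at infinity, and is therefore zero. This forces $\phi_\infty=0$ outside $B_3$, hence $\phi_\infty=0$ and $Y=0$. We conclude that $f_\infty=0$ and $q_\infty=0$.

On $A$ the map $\Phi$ is holomorphic and $\Phi^*g=g_0$, that is,
\[
(1+f\circ\Phi)\,e^{2\lambda\circ\Phi}\,|1+\phi'|^2=e^{2\lambda}.
\]
Thus $|\Rea\log(1+\phi')|\le C(|f\circ\Phi|+|\phi|)$. The function $\log(1+\phi')$ contains only negative powers of $z$. On each circle $|z|=r$, its $L^2$ norm is therefore $\sqrt2$ times that of its real part. We obtain
\[
\|\phi\|_{H^1(A)}\le C\|f\|_{L^2}+C\|\phi\|_{L^2(A)}=C\|f\|_{L^2}+o(\delta),
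\]
which gives the lower bound on $\|f\|_{L^2}$.
\end{proof}

Put $\hat f=f/\delta$. By \cite{Gerard,Tartar}, along a subsequence there is a nonnegative measure $\mu$ on the unit cotangent bundle over $B_3$ such that
\begin{equation}\label{eq:mu}
\int(P\hat f)\,\hat f\,d\mathrm{vol}\longrightarrow\int\sigma_0(P)\,d\mu
\end{equation}
for every classical pseudodifferential operator $P$ of order $0$, with principal symbol $\sigma_0(P)$. By Lemma \ref{lem:weak}, $\mu\ne0$. We describe a unit covector $\xi$ by its angle $\alpha$ in the isothermal frame, so that $\xi(v_\beta)=\cos(\theta-\alpha)$.

\subsection{Continuation to complex sources}

Up to sign, the lowest moment of the linearized data is
\[
\ell(\beta)=\int_N\big(q(d\tau,d\tau)-f\big)\,\omega_\beta .
\]
It is holomorphic on the full strip $|\Ima\beta|<a$ and real on the real axis. A priori it is only $O(\delta)$.

\begin{proposition}[Nonlinear moment condition]\label{prop:moment}
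The functions $\delta^{-2}\ell$ are uniformly bounded on $\Sigma'$, and for $\beta\in\Sigma'$,
\begin{equation}\label{eq:limit}
\delta^{-2}\ell(\beta)\longrightarrow-\frac14\int\frac{\kappa(x,\beta)}{\cos^2(\theta(x,\beta)-\alpha)}\,d\mu(x,\alpha).
\end{equation}
\end{proposition}

\begin{proof}
For $\beta\in\overline\Sigma$ and $w$ supported in $\operatorname{supp}\chi$, define
\[
\mathcal T_\beta w=-\tfrac12\chi R_\beta\,\cN_\beta(w),\qquad w_0=0,\qquad w_{i+1}=\mathcal T_\beta w_i .
\]
By Proposition \ref{prop:R}$(ii)$, each $w_i$ is continuous in $\beta\in\overline\Sigma$ and holomorphic in $\Sigma$. We perform only $m$ steps, so the loss of derivatives is harmless. If $w$ and $w'$ are $O(\delta^{1-})$ and $w-w'=O(\delta^{s-})$, then
\[
\mathcal T_\beta w=O(\delta^{1-}),\qquad \mathcal T_\beta w-\mathcal T_\beta w'=O(\delta^{(s+1)-}).
\]
It follows that $w_i=O(\delta^{1-})$ and $w_m-w_1=O(\delta^{2-})$ on $\overline\Sigma$. For $\beta\in E$, Proposition \ref{prop:R}$(i)$ and Lemma \ref{lem:U} give $U=\mathcal T_\beta U+O(\delta^{m-})$. By induction, $w_m-U=O(\delta^{m-})$ on $E$.

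Consider
\[
\cK(\beta)=\int_N\cN_\beta(w_m)\,\omega_\beta .
\]
This function is holomorphic on $\Sigma$, continuous on $\overline\Sigma$, and bounded by $1$ for large $j$. On $E$ it is $O(\delta^{m-})$, by Lemma \ref{lem:U} and \eqref{eq:moments}. The two-constants theorem and \eqref{eq:gamma} then yield $\cK=O(\delta^3)$ on $\Sigma'$.

On the other hand, expanding $\cN_\beta$ gives
\[
\cK=\ell+\int\langle dw_1,dw_1\rangle\,\omega_\beta+2\int q(d\tau,dw_1)\,\omega_\beta+O(\delta^{3-}).
\]
By Proposition \ref{prop:R}$(iii)$ and Lemma \ref{lem:weak}, $w_1/\delta=\frac12\chi R_\beta\hat f+o(1)$ is bounded in $H^1$, uniformly on $\Sigma'$. The integral containing $q$ is therefore $o(\delta^2)$, and
\[
\delta^{-2}\ell(\beta)=-\frac14\int\big\langle d(\chi R_\beta\hat f),\,d(\chi R_\beta\hat f)\big\rangle\,\kappa\,d\mathrm{vol}+o(1)
\]
uniformly on $\Sigma'$. This proves the boundedness.

Let $P_1,P_2$ be the components of the operator $d\circ\chi R_\beta$ in an orthonormal frame. Over $B_3$ their principal symbols are $\xi_i/\xi(v_\beta)$, which are even in $\xi$. So the transposes $P_i^t$ have the same principal symbols, and $\sum_iP_i^t\kappa P_i$ has principal symbol $\kappa|\xi|^2/\xi(v_\beta)^2$. Now \eqref{eq:limit} follows from \eqref{eq:mu}.
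\end{proof}

\subsection{Positivity}

By reflection and the maximum principle, $\delta^{-2}\ell$ is uniformly bounded on $|\Ima\beta|\le2a/3$. In the interior of this strip it converges, along a subsequence, to a holomorphic function $\ell_\infty$ that is real on the real axis. Define
\[
T(\beta)=\int\tan\big(\theta(x,\beta)-\alpha\big)\,d\mu(x,\alpha),\qquad\beta\in\Sigma .
\]
This function is holomorphic and $2\pi$-periodic. Since $\Ima\theta>0$ and $\mu\ne0$, we have $\Ima T>0$.

By Proposition \ref{prop:moment} and analytic continuation, $T'=-4\ell_\infty$ for $0<\Ima\beta<2a/3$. Hence $T$ extends holomorphically across the real axis, and $\Ima T$ equals a constant $c_0$ on that axis. By Cauchy's theorem, the mean of $T$ over a period of the line $\Ima\beta=t$ does not depend on $t$. It follows that
\begin{equation}\label{eq:c0}
c_0>0 .
\end{equation}
We now compute $c_0$ at a measured source.

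\begin{lemma}\label{lem:visible}
If $\beta\in E$, then $\displaystyle\int\frac{d\mu(x,\alpha)}{\cos^2(\theta(x,\beta)-\alpha)}<\infty$.
\end{lemma}

\begin{proof}
Here $U$ is real and $\omega_\beta$ is positive. From $\int\cN_\beta(U)\omega_\beta=O(\delta^{m-})$ and $\ell(\beta)=O(\delta^2)$, we get
\[
\|dU\|_{L^2}^2\le C\delta^2+C\delta\|dU\|_{L^2}.
\]
So $\hat U=U/\delta$ is bounded in $H^1$. By Lemmas \ref{lem:U} and \ref{lem:weak}, $\hat f=2v_\beta\hat U+o(1)$ in $L^2$. Any weak limit of $\hat U$ is thus compactly supported and constant along the fan, hence zero. By Rellich's theorem, $\hat U\to0$ in $L^2$.

For $\eta>0$, let $Q_\eta$ be a compactly supported operator of order $0$ with principal symbol $\chi\,(\cos^2(\theta-\alpha)+\eta)^{-1/2}$. The principal symbol of $Q_\eta v_\beta$ is bounded by $C|\xi|$, with $C$ independent of $\eta$. Hence
\[
\|Q_\eta v_\beta\hat U\|_{L^2}\le C\|\hat U\|_{H^1}+C_\eta\|\hat U\|_{L^2}.
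\]
By \eqref{eq:mu},
\[
\int\frac{d\mu}{\cos^2(\theta-\alpha)+\eta}=\lim_{j\to\infty}\|Q_\eta\hat f\|^2_{L^2}\le C .
\]
Letting $\eta\to0$ proves the lemma.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:main}]
Fix $\beta\in E$ and write $\theta(x,\beta+it)-\alpha=s+iy$. Then $y$ is comparable to $t$, and $s=\theta(x,\beta)-\alpha+O(t^2)$. So
\[
\Ima\tan(s+iy)=\frac{\sinh y\cosh y}{\cos^2s+\sinh^2y}\le\frac{Ct}{\cos^2(\theta(x,\beta)-\alpha)} .
\]
By Lemma \ref{lem:visible}, $\Ima T(\beta+it)\to0$ as $t\downarrow0$. Thus $c_0=0$, contradicting \eqref{eq:c0}. No sequence satisfies \eqref{eq:contra}, and the theorem follows.
\end{proof}

\section{Smooth reference metrics - Proof of Theorem \ref{thm:fail}}\label{sec:fail}

The argument is a dimension count of the kind used in \cite{Mandache,KRS}. Choose coordinates $(t,y)$ centered at $x_0$ with $dt(x_0)=\xi_0$. On a small convex ball around $x_0$, contained in $K$, we have $dt(v_\beta)>0$ for all $\beta\in\Gamma$. Let $\chi$ now be a cutoff equal to $1$ near $x_0$ and supported in a much smaller ball. Consider the layered perturbations
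\[
g_F=(1+\chi\,F(t))\,g_0,\qquad F\in\mathcal B=\{F\in C^\infty(\mathbb R):\ \|F\|_{C^4}<c\}.
\]
For small $c$ these metrics lie in $\cS$, and the functions $D_F=d_{g_F}-d_{g_0}$ are bounded in $C^2(\partial M\times\partial M)$. Fix a compact interval $J$ around $0$ with $\chi=1$ on $J\times J$.

\begin{lemma}\label{lem:layer}
If $c$ is small enough, then:
\begin{itemize}
\item[$(i)$] For every $l$, the set $\{D_F:F\in\mathcal B\}$ is bounded in $C^l(\Gamma\times\partial M)$.
\item[$(ii)$] $\|F-F'\|_{L^2(J)}^2\le C\,\Delta_0(g_F,g_{F'})$ for all $F,F'\in\mathcal B$.
\end{itemize}
\end{lemma}

\begin{proof}
$(i)$ The $g_F$-geodesics from $\Gamma$ are $C^1$-close to those of $g_0$, so they cross a neighborhood of $\operatorname{supp}\chi$ with $t$ strictly increasing. Solve $|\xi|_{g_0}^2=1+\chi F(t)$ for the momentum dual to $t$, and use $t$ as the time variable. This gives a system of differential equations for $y$, its dual momentum and the length. The right side is smooth in the unknowns and involves $F$ only through the value $F(t)$. Differentiating with respect to initial data therefore never differentiates $F$.

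Hence the exit point and the length, as functions of the source and the initial angle, are bounded in every $C^l$. They are also $C^1$-close to those of $g_0$. The inverse function theorem, applied on the compact set of rays meeting the ball, gives $(i)$. On the other rays $D_F=0$.

$(ii)$ In the coordinate $z$, the metrics $g_F$ are simple and conformally Euclidean. Mukhometov's estimate \cite{Muk} bounds the $L^2$ norm of the difference of two refractive indices by the $H^1$ norm of the difference of their boundary distances. Together with interpolation, it gives
\[
\|F-F'\|_{L^2(J)}^2\le C\|D_F-D_{F'}\|_{H^1}^2\le C\|D_F-D_{F'}\|_{C^0}\le C\Delta_0(g_F,g_{F'}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fail}]
Fix $F\in\mathcal B$ and $i\ge4$. For a large integer $L$, take $L^2+1$ disjointly supported translates in $J$ of a bump rescaled to width comparable to $L^{-2}$. In their span, consider the sphere $\|P\|_{L^2}=L^{-2i-2}$. On it, $\|P\|_{C^i}=O(L^{-1})$, so $F\pm P\in\mathcal B$.

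Map $P$ to the values of $D_{F+P}$ on a uniform $L\times L$ grid in $\Gamma\times\partial M$. By the Borsuk--Ulam theorem, there is a $P$ such that $D_{F+P}-D_{F-P}$ vanishes on the grid. By Lemma \ref{lem:layer}$(i)$ and local polynomial interpolation, this difference is $O(L^{-l})$ on $\Gamma\times\partial M$ for every $l$. Taking $L$ large, we obtain a nonzero $P$, as small as we like in $C^i$, with
\begin{equation}\label{eq:pair}
\eps(g_{F+P},g_{F-P})\le\|P\|_{L^2}^{\,i}.
\end{equation}

Start from $F_{i_0-1}=0$ with $i_0$ large. For $i\ge i_0$, apply \eqref{eq:pair} to $F_{i-1}$ to obtain $P_i$, and set
\[
F_i=F_{i-1}+P_i,\qquad g_i=g_{F_{i-1}-P_i},\qquad \eta_i=\|P_i\|_{L^2}<\tfrac12 .
\]
Choose the successive $P_i$ so small that $F_i$ converges in $C^\infty$ to some $F_*\in\mathcal B$, that $\|F_*-F_i\|_{C^0}\le\eta_i^{\,i}$ for all $i$, and that all the metrics lie in the prescribed neighborhood of $g_0$. Let $g_*=g_{F_*}$. Then $g_i\to g_*$ and $\eps(g_i,g_*)\le C\eta_i^{\,i}$. By Lemma \ref{lem:layer}$(ii)$, $\Delta_0(g_i,g_*)\ge\eta_i^2/C$ for large $i$. This proves the theorem.
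\end{proof}

\section{On the possibility of extensions}\label{sec:ext}

Estimate \eqref{eq:main} compares a smooth metric with an analytic one. By Theorem \ref{thm:fail}, it cannot be upgraded to an estimate between two arbitrary smooth metrics. It says that an anomaly in an analytic medium cannot hide from a short scan. It does not say that the anomaly can be stably reconstructed.

The proof uses dimension two in Proposition \ref{prop:R}, where $v_\beta$ becomes a Cauchy--Riemann operator once the source leaves the real axis. In higher dimensions a single complex vector field is not elliptic, and we prove nothing there. In particular, Michel's boundary rigidity conjecture in dimension at least three is not addressed. We also do not know the optimal exponent in \eqref{eq:main}.

\end{document}
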